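\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Lip}{\operatorname{Lip}}
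\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Mixing for NLS with one real noise]{Exponential mixing for nonlinear Schr\"odinger equations driven by a single real noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the locally damped defocusing Schr\"odinger equation on the circle, forced by a bounded noise with finitely many arbitrary smooth spatial profiles. We prove that it mixes exponentially, towards a measure with absolutely continuous finite-dimensional marginals, if and only if the damping and the profiles have no common symmetry. In particular one real random process is enough, and its profile may be supported in an arbitrarily short interval. This improves a theorem of Chen, Xiang and Zhang, which uses four real processes on two Fourier modes. The proof combines state-dependent Lie brackets, unique continuation, and a rigidity argument from inverse spectral theory.
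\end{abstract}

\maketitle

\section{Introduction}

A damped and randomly forced dispersive equation is expected to forget its initial state and to approach one statistical equilibrium. For the nonlinear Schr\"odinger (NLS) equation this is delicate to prove, because the flow does not regularize and because damping and forcing may each reach only a small part of the system.

One would like to know how little randomness suffices. Chen, Xiang and Zhang \cite{CXZ} recently proved exponential mixing for the locally damped NLS equation on the circle, with bounded noise on the modes $1$ and $e^{ix}$. This amounts to four independent real processes. Their proof requires the forced directions to be \emph{saturating}: repeated multiplication through the nonlinearity must produce a dense set of functions. A single spatial profile never has this property.

We show that one real process is nevertheless enough. For any number of smooth profiles and any damping, the only obstruction to nondegenerate exponential mixing is a symmetry of the equation.

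\subsection{Main result}

Let $p\ge3$ be an odd integer and $\T=\R/2\pi\mathbb Z$. We consider
\begin{equation}\label{NLS}
iu_t+u_{xx}+ia(x)u=|u|^{p-1}u+\sum_{j=1}^m\xi_j(t)h_j(x),\qquad u(0)=u_0\in H^1(\T),
\end{equation}
where $m\ge1$, the processes $\xi_j$ are real, and the following conditions hold.

\begin{itemize}
\item[$(\mathbf{S1})$] (Damping and profiles) The function $a\in C^\infty(\T)$ is non-negative and $a\not\equiv0$. The profiles $h_1,\dots,h_m\in C^\infty(\T;\C)$ are not all zero.

\item[$(\mathbf{S2})$] (Bounded rough noise) The restrictions of $\xi=(\xi_1,\dots,\xi_m)$ to the intervals $[n-1,n)$ are i.i.d.\ elements of $\cE=L^2(0,1;\R^m)$ and are almost surely rough. Their law $\ell$ is that of $\sum_k\beta_k\psi_k$, where $(\psi_k)$ is an orthonormal basis of $\cE$. The real random variables $\beta_k$ are independent and satisfy $|\beta_k|\le b_k$ for constants with $\sum b_k^2<\infty$. Each $\beta_k$ has a lower semicontinuous density whose support contains $0$.
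\end{itemize}

For $m=1$, \emph{rough} means that the path is not $C^\infty$ on any interval. The general notion is given in Definition~\ref{def:rough}. Every Haar series with nonzero summable weights, and with i.i.d.\ bounded coefficients having a density as above, satisfies $(\mathbf{S2})$; see Lemma~\ref{lem:Haar}.

\begin{definition}
A \emph{symmetry} of \eqref{NLS} is a pair $(g,\omega)$, where $g(x)=\pm x+\theta$ is an isometry of $\T$ other than the identity, $\omega\in\C$, $|\omega|=1$, and
\[
a\circ g=a,\qquad h_j\circ g=\omega h_j\quad(1\le j\le m).
\]
\end{definition}

The states $u_n=u(n)$ form a Markov chain in $H^1(\T)$. Let
\[
E(u)=\int_\T\Big(\tfrac12|u|^2+\tfrac12|u_x|^2+\tfrac1{p+1}|u|^{p+1}\Big)dx .
\]

\begin{maintheorem}
Assume $(\mathbf{S1})$ and $(\mathbf{S2})$.
\begin{itemize}
\item[(i)] Suppose that \eqref{NLS} has no symmetry. Then $(u_n)$ has a unique invariant measure $\mu$, and there are $C,\gamma>0$ such that
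\begin{equation}\label{mix}
\|\mathscr D(u_n)-\mu\|_L^*\le C(1+E(u_0))e^{-\gamma n}\qquad(u_0\in H^1(\T),\ n\ge0).
\end{equation}
The support of $\mu$ is bounded in every $H^k(\T)$. For every bounded real-linear surjection $\Pi\colon H^1(\T)\to\R^d$, the measure $\Pi_*\mu$ is absolutely continuous.
\item[(ii)] Suppose that $(g,\omega)$ is a symmetry. Then some invariant measure is carried by the proper closed subspace $\{u:u\circ g=\omega u\}$. In particular the conclusion of {\rm(i)} fails.
\end{itemize}
\end{maintheorem}

\begin{corollary}\label{cor}
Let the force be $\xi(t)h(x)$ with one real process $\xi$ satisfying $(\mathbf{S2})$, and let $k\ne0$ be an integer. The conclusion of {\rm(i)} holds in each of the following cases:
\begin{itemize}
\item[(a)] $h=1+e^{ix}$, for every damping;
\item[(b)] $h=\chi(x)e^{ikx}$, where $\chi\not\equiv0$ is smooth, real and supported in an arc of length less than $\pi$, for every damping;
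\item[(c)] $h=e^{ikx}$, if no nontrivial rotation preserves $a$; this is so whenever $a$ is supported in an arc of length less than $\pi$;
\item[(d)] $h=1$, if no nontrivial rotation and no reflection preserves $a$.
\end{itemize}
\end{corollary}

\begin{remark}
The Main Theorem of \cite{CXZ} is the case $m=4$, with profiles that are positive multiples of $1,i,e^{ix},ie^{ix}$, with Haar weights $cj^{-q}$, $q>1$, and with Lipschitz densities (see also Remark~\ref{rem:Haar}). Case (a) replaces its four processes by one, which is the least possible number. Case (c) shows that one Fourier mode suffices when the damping is localized. Case (b) gives mixing for a noise localized both in physical space and in Fourier modes, a problem raised in \cite[Section~1.2.1]{CXZZ}.
\end{remark}

\begin{remark}
The equivalence in the Main Theorem concerns mixing together with nondegeneracy of $\mu$. We do not decide for which symmetric equations uniqueness itself fails. The noise is bounded, so white noise is not covered, and the constants in \eqref{mix} are not explicit.
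\end{remark}

\subsection{Strategy and ingredients}

\subsubsection{A criterion for mixing}
We follow the scheme of \cite{KNS,CXZ}. Trajectories approach a compact set of smooth functions. The derivative of the flow in the initial state is a strict contraction plus a compact operator. If the derivative in the noise has dense range, then a small shift of the noise cancels the compact part. We need a version of this scheme that works over several time steps and with less regular densities, and we give a short direct proof. The main work is to show that the range is dense.

\subsubsection{Control with one profile}
Starting from one profile $h$, saturation produces only functions of the form $F(|h|^2)h$. These are not dense, since $|h|$ cannot be injective on a circle. We use three ingredients in its place.

\begin{itemize}
\item The Lie algebra of the system contains state-dependent fields of the form $F(|f|^2)f\,\overline{(u/f)}{}^{\,j}$, where $|f|$ is not constant. They separate the points of a level set of $|f|$ whenever the solution $u$ does.
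\item Once the points are separated, an adjoint solution that annihilates the range vanishes on an open set. By unique continuation it vanishes everywhere.
\item By analyticity, separation holds almost surely unless two points are never separated by any solution issued from $0$. In that case we obtain identities for the Green function of $i\partial_x^2-a$. An argument of Borg--Marchenko type turns these local identities into a global symmetry.
\end{itemize}

\subsection{Related literature}

\subsubsection{Parabolic equations}
Hairer and Mattingly \cite{HM06,HM08} proved ergodicity and a spectral gap for the Navier--Stokes system with highly degenerate white noise. State-dependent brackets appear in the work on the Boussinesq system \cite{FGRT}. Kuksin, Nersesyan and Shirikyan \cite{KNS} treated bounded noise and introduced the observability condition on which our notion of roughness is modelled. Nersesyan \cite{Ner} obtained mixing for the Ginzburg--Landau equation with a force localized in both physical and Fourier space. The use of analyticity to pass from one control to almost every control, and to study finite-dimensional marginals, is taken from \cite{AKSS}.

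\subsubsection{Dispersive equations}
Debussche and Odasso \cite{DO} proved polynomial mixing for the cubic NLS equation with many forced modes. Exponential mixing with local damping and many forced modes is due to Chen, Xiang, Zhang and Zhao \cite{CXZZ}, whose deterministic estimates we use. The closest result to ours is \cite{CXZ}. For degenerate white noise, Liu and Lu \cite{LL} obtained a spectral gap for a cubic wave equation. Liu, Lu and Shi \cite{LLS} proved polynomial mixing for the cubic NLS equation on $\T^3$ with constant damping and saturating profiles, and gave an example with three profiles. These two papers also split the dynamics into a stable and a compact part.

Saturation for NLS goes back to Sarychev \cite{Sar}. Buffe, Duca and Parada \cite{BDP} characterize it on manifolds by a Stone--Weierstrass theorem, and Step~1 of Lemma~\ref{lem:fields} is of that kind. Step~4 of Proposition~\ref{prop:rigid} adapts Bennewitz's proof \cite{Ben} of the local Borg--Marchenko theorem. We know of no earlier mixing theorem for NLS with one real noise of arbitrary size.

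\subsection{Organization}
Section~\ref{sec:RDS} contains the abstract criterion, and Section~\ref{sec:dyn} the facts on the deterministic flow. Section~\ref{sec:control} proves density of the range. The Main Theorem is deduced in Section~\ref{sec:proof}. The appendices treat Haar series and unique continuation.

\subsection{Notation and convention}
Function spaces are regarded as real vector spaces, and $\langle\varphi,v\rangle=\re\int_\T\bar\varphi v$. We write $\mathscr D(\cdot)$ for a law, $\Lip F$ for the Lipschitz constant of $F$, and $\osc F=\sup F-\inf F$. The norm $\|\cdot\|_L^*$ is dual to $\|F\|_\infty+\Lip F$. Throughout,
\[
p=2\nu+1,\qquad L=i\partial_x^2-a,\qquad \cN(u)=i|u|^{2\nu}u,\qquad \cF=L-\cN,\qquad \hat h_j=-ih_j .
\]

\section{A mixing criterion for random dynamical systems}\label{sec:RDS}

\subsection{The criterion}

Let $X$ and $\cE$ be separable Hilbert spaces. Let $S\colon X\times\cE\to X$ be a $C^2$ map which, together with its first two derivatives, is bounded on bounded sets. Consider the chain $x_n=S(x_{n-1},\eta_n)$, where the $\eta_n$ are i.i.d.\ with law $\ell$, and put $K=\supp\ell$. Write $S_n(x;\zeta)$, $\zeta\in\cE^n$, for the iterates and $P_n$ for the transition operators.

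Fix a compact set $Y\subset X$ and an integer $n_*\ge1$. Set $\cS=S_{n_*}$, $\cP=P_{n_*}$ and $\lambda=\ell^{\otimes n_*}$.

\begin{itemize}
\item[$(\mathbf{H1})$] \textbf{Asymptotic compactness.} As $n\to\infty$, $\dist(S_n(x;\zeta),Y)\to0$ uniformly for $x$ in bounded sets and $\zeta\in K^n$. There are a bounded set $B_0$, a number $\varkappa>0$ and a function $G\colon X\to[1,\infty)$ such that $S_n(x;K^n)\subset B_0$ whenever $e^{\varkappa n}\ge G(x)$.
\item[$(\mathbf{H2})$] \textbf{Contraction modulo compact operators.} There is $q_0<1$ such that, for $y\in Y$ and $\zeta\in K^{n_*}$, the operator $D_x\cS(y,\zeta)$ is the sum of a compact operator and an operator of norm at most $q_0$.
\item[$(\mathbf{H3})$] \textbf{Dissipation.} $S_n(x;0)\to0$ uniformly on bounded sets.
\item[$(\mathbf{H4})$] \textbf{Dense range.} For every $y\in Y$ and $\lambda$-almost every $\zeta$, the operator $D_\zeta\cS(y,\zeta)$ has dense range.
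\item[$(\mathbf{H5})$] \textbf{Product structure.} $\ell$ is the law of a series $\sum\beta_k\psi_k$ as in $(\mathbf{S2})$.
\end{itemize}

\begin{theorem}\label{thm:crit}
Under $(\mathbf{H1})$--$(\mathbf{H5})$ the chain has a unique invariant measure $\mu$. It is supported in $Y$, and there are $C,\gamma>0$ with
\[
\|P_n(x,\cdot)-\mu\|_L^*\le CG(x)e^{-\gamma n}\qquad(x\in X,\ n\ge0).
\]
Moreover $\Pi_*\mu$ is absolutely continuous for every bounded linear surjection $\Pi\colon X\to\R^d$.
\end{theorem}

This is a variant of \cite[Theorem~2.3]{CXZ}. The regularized inverse used in the proof comes from \cite{HM06,KNS}, and the passage from Lemma~\ref{lem:DF} to mixing follows the idea of \cite{HM08}.

By $(\mathbf{H5})$, the set $K$ is compact and contains $0$. The measure $\lambda$ has the same product form in an orthonormal basis of $\cE^{n_*}$, again denoted by $(\psi_k)$. Let $\Pi_M$ be the projection onto its first $M$ vectors, and write $\zeta=(\zeta',\zeta'')$ with $\zeta'\in\R^M$. Then $\lambda=\rho(\zeta')\,d\zeta'\otimes\lambda''$ with $\rho$ lower semicontinuous.

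\subsection{A Lipschitz estimate}

\begin{lemma}\label{lem:DF}
There are an open set $\mathcal O\supset Y$ and constants $q<1$ and $C$ such that
\begin{equation}\label{DF}
|\cP F(y')-\cP F(y)|\le(q\Lip F+C\osc F)\|y'-y\|
\end{equation}
for all $y,y'\in\mathcal O$ and all bounded Lipschitz $F\colon X\to\R$.
\end{lemma}

\begin{proof}
Fix $q_0<q_1<q<1$ and $y_0\in Y$. Let $J(\zeta)=D_x\cS(y_0,\zeta)$ and $A(\zeta)=D_\zeta\cS(y_0,\zeta)$. For $\varepsilon>0$ and $M\ge1$ put
\[
Q=(\varepsilon+A\Pi_MA^*)^{-1},\qquad R=\Pi_MA^*QJ .
\]
Then $J-AR=\varepsilon QJ$ and $\|\varepsilon Q\|\le1$. If $A(\zeta)$ has dense range, the spectral theorem for $AA^*$ shows that $\varepsilon Q\to0$ strongly when first $M\to\infty$ and then $\varepsilon\to0$. Strong convergence is uniform on compact sets. Hence $(\mathbf{H2})$ and $(\mathbf{H4})$ give
\[
\limsup_{\varepsilon\to0}\ \limsup_{M\to\infty}\|\varepsilon QJ\|\le q_0\qquad\lambda\text{-a.e.}
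\]
By Fatou's lemma we can fix $\varepsilon$ and $M$ with $\int\|J-AR\|\,d\lambda<q_1$.

Let $\Lambda$ be a Lipschitz constant for $\cS(\cdot,\zeta)$ on $B(y_0,1)$, uniform in $\zeta\in K^{n_*}$. As $\rho$ is lower semicontinuous, there is $\tilde\rho\in C_c^\infty(\R^M)$ with $0\le\tilde\rho\le\rho$ and $\Lambda\int(\rho-\tilde\rho)<(q-q_1)/2$. Put $\tilde\lambda=\tilde\rho\,d\zeta'\otimes\lambda''$.

Let $y,y'\in B(y_0,\delta)$ with $\delta$ small, and set $v=y'-y$ and $\Psi(\zeta)=\zeta-R(\zeta)v$. By Taylor's formula,
\[
\|\cS(y',\Psi(\zeta))-\cS(y,\zeta)\|\le\big(\|(J-AR)(\zeta)\|+C\delta\big)\|v\|\qquad(\zeta\in K^{n_*}).
\]
The map $\Psi$ changes only $\zeta'$. On a fixed open ball containing $\supp\tilde\rho$ it is within $C\|v\|$ of the identity in $C^1$, uniformly in $\zeta''\in\supp\lambda''$. A change of variables in $\R^M$ therefore gives $\|\Psi_*\tilde\lambda-\tilde\lambda\|_{\rm var}\le C\|v\|$. Now
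\begin{align*}
\cP F(y')-\cP F(y)={}&\int\big[F(\cS(y',\zeta))-F(\cS(y,\zeta))\big]\,d(\lambda-\tilde\lambda)\\
&+\int\big[F(\cS(y',\Psi(\zeta)))-F(\cS(y,\zeta))\big]\,d\tilde\lambda
+\int F(\cS(y',\zeta))\,d(\tilde\lambda-\Psi_*\tilde\lambda).
\end{align*}
The three terms are bounded by $\|v\|$ times $\frac12(q-q_1)\Lip F$, $(q_1+C\delta)\Lip F$ and $C\osc F$, respectively. So \eqref{DF} holds on $B(y_0,\delta)$ for some $\delta=\delta(y_0)>0$.

Cover $Y$ by finitely many balls $B(y_0,\delta(y_0)/2)$. Let $\mathcal O$ be their union and $\delta_0$ their least radius. The estimate is proved when $\|y'-y\|<\delta_0$, and is trivial with $C\ge1/\delta_0$ otherwise.
\end{proof}

\subsection{Mixing and absolute continuity}

\begin{proof}[\bf Proof of Theorem~\ref{thm:crit}]
Let $\cU$ be the closure of $\bigcup_{n\ge n_0}S_n(B_0;K^n)$. By $(\mathbf{H1})$, for $n_0$ large it is a bounded subset of $\mathcal O$, and $S(\cU,K)\subset\cU$. A bounded Lipschitz function on $\cU$ extends to $X$ with the same Lipschitz constant and oscillation. We may thus iterate \eqref{DF} on $\cU$, and we find $C_1\ge1$ with
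\[
\Lip(\cP^kF)\le q^k\Lip F+C_1\osc F\qquad(k\ge1).
\]
Put $r=1/(4C_1)$. By $(\mathbf{H3})$, the local Lipschitz continuity of $S$ and the fact that $0\in K$, there are $k_0$ and $\pi_0>0$ such that $P_{k_0n_*}(y,B(0,r))\ge\pi_0$ for all $y\in\cU$. Hence
\[
\osc(\cP^{k_0}F)\le(1-\pi_0)\osc F+2r\pi_0\Lip F .
\]
Applied to $\cP^kF$, this gives $\osc(\cP^{k_0+k}F)\le(1-\pi_0/2)\osc F+q^k\Lip F$. For $k$ large, $\cP^{k_0+k}$ therefore contracts the seminorm $\osc F+\frac{\pi_0}{4C_1}\Lip F$ by the factor $1-\pi_0/4$. It follows that
\[
\|P_n(y,\cdot)-P_n(y',\cdot)\|_L^*\le Ce^{-\gamma n}\qquad(y,y'\in\cU),
\]
and we may assume $\gamma\le\varkappa$.

The sequence $P_n(y,\cdot)$ is then Cauchy. Its limit $\mu$ is invariant and independent of $y$, and it is supported in $Y$ by $(\mathbf{H1})$. A trajectory issued from $x$ lies in $\cU$ from time $n_0+\lceil\varkappa^{-1}\log G(x)\rceil$ on. The Markov property gives the stated bound, and uniqueness follows.

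Finally fix $y\in Y$. Let $O_M$ be the open set of $\zeta$ for which $\Pi D_\zeta\cS(y,\zeta)\Pi_M$ is onto. By $(\mathbf{H4})$, $\lambda(\bigcup_MO_M)=1$. For fixed $\zeta''$, the map $\zeta'\mapsto\Pi\cS(y,\zeta)$ is a submersion on the section of $O_M$, so preimages of Lebesgue null sets are null there. By Fubini's theorem $\Pi_*P_{n_*}(y,\cdot)$ is absolutely continuous. We conclude by integrating against $\mu(dy)$.
\end{proof}

We shall also need the following fact, a version of which appears in \cite{AKSS}.

\begin{lemma}\label{lem:zero}
Assume $(\mathbf{H5})$. If $F\colon\cE^n\to\R$ is real-analytic and $F\not\equiv0$, then $F\ne0$ almost everywhere for $\ell^{\otimes n}$.
\end{lemma}

\begin{proof}
At every point some partial derivative of $F$ along the basis vectors is nonzero, since otherwise $F\equiv0$. So $\{F=0\}$ is covered by countably many sets $\{F_1=0,\ \partial_{\psi_k}F_1\ne0\}$, where $F_1$ is $F$ or one of its partial derivatives. Such a set meets each line parallel to $\psi_k$ in a countable set. It is null by Fubini's theorem.
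\end{proof}

\section{Deterministic dynamics of the Schr\"odinger flow}\label{sec:dyn}

For a control $\zeta\in L^2(0,T;\R^m)$ consider
\begin{equation}\label{det}
u_t=\cF(u)+\sum_{j=1}^m\zeta_j(t)\hat h_j,\qquad u(0)=u_0,
\end{equation}
and put $S_T(u_0;\zeta)=u(T)$. The linearized equation is
\begin{equation}\label{lin}
v_t=iv_{xx}+Vv+W\bar v,\qquad V=-a-i(\nu+1)|u|^{2\nu},\quad W=-i\nu|u|^{2\nu-2}u^2 .
\end{equation}
The next statement is a qualitative form of \cite[Proposition~3.1]{CXZ}. We give an elementary proof, which yields a contraction in the usual norm.

\begin{proposition}\label{prop:compact}
Let $\bar a>0$ be the mean of $a$. For all $u_0\in H^1$ and all $\zeta$, the operator $D_{u_0}S_T(u_0;\zeta)$ on $H^1$ is $e^{-T\bar a}$ times an isometry, plus a compact operator.
\end{proposition}

\subsection{Preliminaries: well-posedness and global stability}\label{sec:prelim}

Equation \eqref{det} is globally well posed in $H^k$ for every $k\ge1$. The map $S_T\colon H^1\times L^2\to H^1$ is smooth, and it and its derivatives are bounded on bounded sets \cite[Section~3.1]{CXZ}. It is real-analytic by the implicit function theorem, because the Duhamel equation is polynomial on $C([0,T];H^1)$ and its linearization is an invertible Volterra equation.

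The only substantial results that we quote are the following.

\begin{proposition}[{\cite[Proposition~2.2 and Theorem~3.1]{CXZZ}, as stated in \cite[Propositions~3.5 and~3.8]{CXZ}}]\label{prop:quoted}
Let $u$ solve $iu_t+u_{xx}+iau=|u|^{p-1}u+\eta$ with $u(0)=u_0\in H^1$.
\begin{itemize}
\item[(a)] There are $C,c>0$ such that $E(u(t))\le Ce^{-ct}E(u_0)$ if $\eta=0$.
\item[(b)] Given $R>0$ and $k\ge2$, there are $C,\varkappa>0$ and a bounded set $Y_k\subset H^k$ such that, if $\sup_n\int_{n-1}^n\|\eta\|_{H^k}^2\,dt\le R$, then
\[
\dist_{H^1}(u(t),Y_k)\le C(1+E(u_0))e^{-\varkappa t}\qquad(t\ge0).
\]
\end{itemize}
\end{proposition}

Apply (b) to the forces with unit blocks in $K=\supp\ell$, enlarge each $Y_k$ to a closed ball of $H^k$ centred at $0$, and set
\begin{equation}\label{Y}
Y=\bigcap_{k\ge2}Y_k .
\end{equation}
This set contains $0$, is compact in $H^1$, and is bounded in every $H^k$.

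The adjoint of \eqref{lin} is
\begin{equation}\label{adj}
\varphi_t=-D\cF(u)^*\varphi=i\varphi_{xx}-\bar V\varphi-W\bar\varphi .
\end{equation}
It is well posed in both time directions in $H^{-1}$ and $H^1$, and in every $H^k$ if $u_0$ is smooth. For $\vartheta\in L^2(0,T;\R^m)$ we have
\begin{equation}\label{dual}
\langle\varphi(T),D_\zeta S_T(u_0;\zeta)\vartheta\rangle=\sum_j\int_0^T\vartheta_j(t)\langle\varphi(t),\hat h_j\rangle\,dt .
\end{equation}
We call a solution $\varphi\in C([0,T];H^{-1})$ of \eqref{adj} \emph{invisible} if $\langle\varphi(t),\hat h_j\rangle=0$ for all $t$ and $j$. By \eqref{dual}, this holds exactly when $\varphi(T)$ annihilates the range of $D_\zeta S_T(u_0;\zeta)$.

\subsection{Compactness of the linearization}

\begin{proof}[\bf Proof of Proposition~\ref{prop:compact}]
Let $V_0(t)$ be the spatial mean of $V(t)$, so that $\re V_0=-\bar a$. Put
\[
v^0(t)=\exp\Big(\int_0^tV_0\Big)e^{it\partial_x^2}v(0).
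\]
By Duhamel's formula and Gronwall's inequality, $v(T)-v^0(T)$ is a bounded linear function of
\[
\mathcal Kv(0)=\int_0^te^{-i\tau\partial_x^2}\big[(V-V_0)v^0+W\overline{v^0}\big]d\tau\ \in\ C([0,T];H^1).
\]
It suffices to show that $\mathcal K$ is compact. Since $H^1$ is an algebra, $\mathcal K$ depends continuously in operator norm on its two coefficients in $L^1(0,T;H^1)$. We may therefore replace each coefficient by $\alpha(t)e^{ikx}$ with $\alpha\in C^1$, where $k\ne0$ for the first one. The two resulting operators send $e^{inx}$ to
\[
e^{i(k+n)x}\int_0^t\alpha(\tau)e^{i\tau((k+n)^2-n^2)}d\tau
\qquad\text{and}\qquad
e^{i(k-n)x}\int_0^t\alpha(\tau)e^{i\tau((k-n)^2+n^2)}d\tau .
\]
Both integrals are $O(1/|n|)$ uniformly in $t$, so both operators are norm limits of operators of finite rank.
\end{proof}

\section{Geometric control without saturation}\label{sec:control}

The result of this section is hypothesis $(\mathbf{H4})$.

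\begin{proposition}\label{prop:dense}
Assume $(\mathbf{S1})$ and $(\mathbf{S2})$, and suppose that \eqref{NLS} has no symmetry. There is $n_*$ such that, for every $y\in Y$ and $\ell^{\otimes n_*}$-almost every $\zeta$, the operator $D_\zeta S_{n_*}(y;\zeta)$ has dense range in $H^1$.
\end{proposition}

\subsection{Rough controls and Lie brackets}

\begin{definition}\label{def:rough}
A function $\zeta\in L^2(0,T;\R^m)$ is \emph{rough} if every open subinterval of $(0,T)$ contains a compact interval $I$ of positive length with the following property. For some integer $k\ge0$ we have $\zeta\in H^k(I)$, while $\alpha\cdot\zeta\notin H^{k+1}(I)$ for every nowhere vanishing $\alpha\in H^{k+1}(I;\R^m)$.
\end{definition}

Restrictions and concatenations of rough functions are rough. If $m=1$ and $\zeta$ is not smooth on any interval, then $\zeta$ is rough: take any $I$ and the largest $k$ with $\zeta\in H^k(I)$. The converse is clear.

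By a \emph{field} we mean a map $Z\colon C^\infty(\T)\to C^\infty(\T)$ given by a polynomial in $u$, $\bar u$ and finitely many of their $x$-derivatives, with smooth coefficients. Fields form a real Lie algebra under
\[
[Z,Z'](u)=DZ'(u)Z(u)-DZ(u)Z'(u).
\]
We identify smooth functions with constant fields. Let $\g$ be the smallest Lie subalgebra which contains $\hat h_1,\dots,\hat h_m$, is stable under $\ad\cF$, and whose constant fields form a closed subspace of $C^\infty(\T)$. Denote this subspace by $\cC$.

\begin{lemma}\label{lem:brackets}
Let $u_0$ be smooth, $\zeta$ rough and $\varphi$ invisible. Then $\langle\varphi(t),Z(u(t))\rangle=0$ for all $Z\in\g$ and $t\in[0,T]$.
\end{lemma}

\begin{proof}
For any field $Z$ put $G_Z(t)=\langle\varphi(t),Z(u(t))\rangle$. We have $u\in H^1(0,T;H^k)$ for all $k$ and $\varphi\in C^1([0,T];H^{-3})$. Thus $G_Z\in H^1(0,T)$, and
\begin{equation}\label{GZ}
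G_Z'=G_{[\cF,Z]}+\sum_j\zeta_j\,G_{[\hat h_j,Z]} .
\end{equation}
By induction, if $\zeta\in H^k(I)$ then $G_Z\in H^{k+1}(I)$ for every field $Z$.

Let $\mathfrak a=\{Z:G_Z\equiv0\}$ and $Z\in\mathfrak a$. Suppose that $\alpha=(G_{[\hat h_j,Z]})_{j}$ is nonzero somewhere. Choose $I$ and $k$ as in Definition~\ref{def:rough} inside $\{\alpha\ne0\}$. Then $\alpha\in H^{k+1}(I)$ and $\alpha\cdot\zeta=-G_{[\cF,Z]}\in H^{k+1}(I)$, which is a contradiction. So $\alpha\equiv0$, and \eqref{GZ} gives $G_{[\cF,Z]}\equiv0$. Thus $\mathfrak a$ is stable under $\ad\cF$ and under each $\ad\hat h_j$.

The space $\mathfrak b=\{Z\in\mathfrak a:[Z,\mathfrak a]\subset\mathfrak a\}$ therefore contains the $\hat h_j$. By the Jacobi identity it is a Lie algebra stable under $\ad\cF$. Its constant fields form a closed set, because $[f,Z](u)=DZ(u)f$ is continuous in $f\in C^\infty$. Hence $\g\subset\mathfrak b\subset\mathfrak a$.
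\end{proof}

\subsection{Pointwise Hamiltonian fields}

Fix $f\in\cC$. Put $\varrho=|f|^2$ and $\mathcal D=C_c^\infty((0,\infty);\C)$. Consider polynomials
\[
H(s,z)=\sum F_{jk}(s)z^j\bar z^k,\qquad F_{jk}\in\mathcal D .
\]
For real-valued $H$ define the field
\[
Z_H(u)=if\,(\partial_{\bar z}H)(\varrho,u/f)\quad\text{on }\{f\ne0\},\qquad Z_H(u)=0\quad\text{elsewhere}.
\]
At each point $x$ this is a Hamiltonian vector field in the variable $z=u(x)/f(x)$. Therefore
\[
[Z_H,Z_{H'}]=Z_{\{H,H'\}},\qquad \{H,H'\}=i\big(H_{\bar z}H'_z-H_zH'_{\bar z}\big).
\]

\begin{lemma}\label{lem:fields}
Every $Z_H$ belongs to $\g$. In particular, for $F\in\mathcal D$ and $j\ge0$,
\begin{equation}\label{fields}
u\mapsto F(\varrho)f\,\overline{(u/f)}{}^{\,j}\quad\text{belongs to }\g .
\end{equation}
Moreover $L(F(\varrho)f)\in\cC$.
\end{lemma}

\begin{proof}
The polynomials $H$ whose real and imaginary parts define fields in $\g$ form a complex vector space, closed under conjugation and Poisson brackets. Call a monomial $z^j\bar z^k$ \emph{available} if $Fz^j\bar z^k$ lies in this space for every $F\in\mathcal D$. Each $F$ equals $\chi F$ for some real $\chi\in\mathcal D$. So a monomial is available if it is a multiple of the bracket of two available monomials. We must show that all monomials are available.

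\emph{Step 1: degree one.} For $v\in\cC$ we have $(\ad v)(\ad f)^{p-1}\cF=-(p-1)!\,D\cN(f)v$, so $D\cN(f)$ preserves $\cC$. For a real function $\chi$,
\[
D\cN(f)(\chi f)=ip\varrho^\nu\chi f,\qquad D\cN(f)(i\chi f)=-\varrho^\nu\chi f .
\]
Thus $\cC$ contains $\varrho^{2\nu k}f$ and $i\varrho^{2\nu k+\nu}f$ for all $k\ge0$. Each $F\in\mathcal D$ can be written as $F_1(s^{2\nu})+is^\nu F_2(s^{2\nu})$ with $F_1,F_2$ real and smooth on $[0,\infty)$. Approximating $F_1,F_2$ and their derivatives by polynomials, we get $F(\varrho)f\in\cC$. So $z$ and $\bar z$ are available.

\emph{Step 2: degree two.} On $\{f\ne0\}$ we have $\cN=Z_{H_0}$, where $H_0=s^\nu|z|^{2\nu+2}/(\nu+1)$. If $H$ is real and homogeneous of degree one, then $Z_H\in\cC$ and
\begin{equation}\label{first}
[Z_H,\cF]=LZ_H-Z_{\{H,H_0\}}\in\g .
\end{equation}
The field $LZ_H$ is constant, so one more bracket with a constant field removes it. Poisson brackets with $z$ and $\bar z$ are multiples of $\partial_{\bar z}$ and $\partial_z$. Hence every monomial obtained from $|z|^{2\nu+2}$ by at least two differentiations is available. This covers $z^2$, $z\bar z$ and $\bar z^2$. It also covers $z\bar z^2$ if $\nu\ge2$.

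\emph{Step 3: the monomial $z\bar z^2$ for $\nu=1$.} Here $\{\re(F\bar z),H_0\}=\re(isFz\bar z^2)$. By \eqref{first}, for each $F\in\mathcal D$ there is a constant field $c$, supported in $\varrho^{-1}(\supp F)$, such that $c+Z_{\re(Fz\bar z^2)}\in\g$. Take a real $\chi\in\mathcal D$ equal to $1$ on $\supp F$, and bracket with the linear field $Z_{\chi\re\bar z^2}$. We obtain
\[
c'+Z_{\re(iF\bar z^3)}+Z_{\re(2i\bar Fz\bar z^2)}\in\g,
\]
where $c'$ is again constant and supported in $\varrho^{-1}(\supp F)$. Let $\mathsf R=Z_{\chi|z|^2}\in\g$, so that $\mathsf R(u)=i\chi(\varrho)u$. We have
\[
[\mathsf R,c']=-ic',\qquad \{|z|^2,z^j\bar z^k\}=i(j-k)z^j\bar z^k .
\]
Thus $(\ad\mathsf R)^2+1$ kills the first and third terms and multiplies the second by $-8$. So $\bar z^3$ is available, and so is $\{z^2,\bar z^3\}=-6iz\bar z^2$.

\emph{Step 4: all degrees.} The identity $\{z\bar z^2,\bar z^k\}=-ik\bar z^{k+1}$ makes every $\bar z^k$ available. The identity $\{z^2,z^j\bar z^k\}=-2ikz^{j+1}\bar z^{k-1}$ then gives all monomials. We get \eqref{fields} from $H=\re(F\bar z^{j+1})$. Finally \eqref{first} now shows that $LZ_H\in\g$ for $H$ of degree one.
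\end{proof}

\begin{lemma}\label{lem:nonconst}
If \eqref{NLS} has no symmetry, then $\cC$ contains a function of non-constant modulus.
\end{lemma}

\begin{proof}
Suppose not, and take $f\in\cC\setminus\{0\}$. By Lemma~\ref{lem:fields}, $if$ and $Lf$ belong to $\cC$. For $v\in\cC$ the functions $|v|$, $|v+f|$ and $|v+if|$ are constant, so $v\in\C f$. In particular $Lf/f$ is constant. Writing locally $f=|f|e^{i\phi}$, we find
\[
Lf/f=-\phi''-a-i(\phi')^2 .
\]
Hence $\phi'$ is constant, and then so is $a$. All the $h_j$ are multiples of one exponential $e^{ikx}$. Every nontrivial rotation thus gives a symmetry, which is a contradiction.
\end{proof}

\subsection{Separation of points}

For the rest of the section we assume that there is no symmetry, and we fix $f\in\cC$ with $\varrho=|f|^2$ not constant. By Sard's theorem there is an open interval $\cI\subset(0,\infty)$ such that $\varrho^{-1}(\cI)$ is a union of disjoint arcs $I_1,\dots,I_N$, $N\ge1$, each of which $\varrho$ maps diffeomorphically onto $\cI$. Let $\sigma_k\colon\cI\to I_k$ be the inverses. For a function $v$ and a distribution $\varphi$ on $\T$, set
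\[
z_k[v]=(v/f)\circ\sigma_k,\qquad \varphi_k=|\sigma_k'|\,(\varphi\bar f)\circ\sigma_k .
\]
Apply Lemma~\ref{lem:brackets} to the fields \eqref{fields} with $F\in C_c^\infty(\cI;\C)$, and change variables on each arc. For smooth $u_0$, rough $\zeta$ and invisible $\varphi$, we obtain the Vandermonde system
\begin{equation}\label{Vdm}
\sum_{k=1}^Nz_k[u(t)]^{\,j}\,\varphi_k(t)=0\quad\text{as distributions on }\cI\qquad(j\ge0,\ t\in[0,T]).
\end{equation}

Let $\mathscr R$ be the set of all states $S_T(0;\zeta)$ with $T>0$ and $\zeta\in L^2(0,T;\R^m)$. For each pair $k,l$, the set
\[
\{s\in\cI:\ z_k[v](s)=z_l[v](s)\ \text{for all }v\in\mathscr R\}
\]
is closed in $\cI$. After shrinking $\cI$ and the arcs finitely many times, each of these sets is either $\cI$ or empty. We write $k\sim l$ in the first case. This is an equivalence relation.

\begin{lemma}\label{lem:sep}
For each $s\in\cI$ there is an integer $n_*\ge1$ such that, for every $y\in Y$ and $\ell^{\otimes n_*}$-almost every $\zeta$,
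\[
z_k[S_{n_*}(y;\zeta)](s)\ne z_l[S_{n_*}(y;\zeta)](s)\qquad\text{whenever }k\not\sim l .
\]
\end{lemma}

\begin{proof}
If $k\not\sim l$, some control steers $0$ to a state $v$ with $z_k[v](s)\ne z_l[v](s)$. By waiting at $0$ beforehand, we can arrange that these finitely many controls have the same integer duration. By continuity they have the same effect on all initial states in a small ball about $0$. By Proposition~\ref{prop:quoted}(a), the zero control brings all of $Y$ into this ball in a fixed integer time. Let $n_*$ be the total duration. For each $y\in Y$, the real-analytic function
\[
\zeta\mapsto\big|z_k[S_{n_*}(y;\zeta)](s)-z_l[S_{n_*}(y;\zeta)](s)\big|^2
\]
is then not identically zero, and Lemma~\ref{lem:zero} applies.
\end{proof}

\subsection{From local coincidences to a global symmetry}

\begin{proposition}\label{prop:rigid}
Every class of $\sim$ has exactly one element.
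\end{proposition}

\begin{proof}
Suppose that, after relabelling, $\Gamma=\{1,\dots,n\}$ is a class with $n\ge2$. We shall construct a symmetry. All indices $k,l$ below belong to $\Gamma$, unless they are summed over all arcs as in \eqref{Vdm}. For $F\in C_c^\infty(\cI;\C)$ put
\[
v_F=\sum_{k\in\Gamma}\mathbf 1_{I_k}F(\varrho)f .
\]

\emph{Step 1: reduction to the linear flow.} We claim that
\begin{equation}\label{linrel}
z_k[e^{\tau L}v]=z_l[e^{\tau L}v]\quad\text{on }\cI,\qquad\text{for }\tau\ge0\text{ and }v=v_F\text{ or }v=h_j .
\end{equation}
Given $\chi\in C_c^\infty(\cI;\C)$, define $\varphi^*\in C^\infty(\T)$ by
\[
\langle\varphi^*,v\rangle=\re\int_\cI\chi\,(z_k[v]-z_l[v])\,ds .
\]
Then $\langle\varphi^*,S_T(0;\zeta)\rangle=0$ for all $T$ and $\zeta$. Differentiating in $\zeta$, we see that along every trajectory issued from $0$ the adjoint solution with $\varphi(T)=\varphi^*$ is invisible. This solution is smooth in $x$. The choice $\zeta=0$ gives $\langle\varphi^*,e^{\tau L}\hat h_j\rangle=0$. As $\chi$ is arbitrary, this proves \eqref{linrel} for $v=h_j$.

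Next fix $s\in\cI$ and $\tau>0$. Take $n_*$ from Lemma~\ref{lem:sep} and put $T=n_*+\tau$. Since $0\in\supp\ell$, there is a sequence of rough controls on $[0,T]$ that tends to $0$ in $L^2$ and satisfies the conclusion of that lemma for $y=0$. For each of these controls $u(n_*)\in\mathscr R$. So two of the $N$ numbers $z_k[u(n_*)](s)$ coincide exactly when their indices are equivalent. Evaluating \eqref{Vdm} at $(n_*,s)$ and inverting the Vandermonde matrix of the distinct values, we get
\[
\sum_{k\in\Gamma}\varphi_k(n_*,s)=0 .
\]
Along the sequence, $u\to0$ in $C([0,T];H^1)$, and hence $\varphi(n_*)\to e^{\tau L^*}\varphi^*$ in $H^1$. Therefore $\sum_{k\in\Gamma}(e^{\tau L^*}\varphi^*)_k(s)=0$. The point $s$ was arbitrary, so integration against $\bar F$ gives $\langle\varphi^*,e^{\tau L}v_F\rangle=0$. This proves \eqref{linrel}.

\emph{Step 2: the arcs are isometric.} Put $g_k=\sigma_k\circ\sigma_1^{-1}\colon I_1\to I_k$ and $\omega_k=(f\circ g_k)/f$, so that $|\omega_k|=1$. Then \eqref{linrel} reads
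\begin{equation}\label{rel}
(e^{\tau L}v)\circ g_k=\omega_k\,e^{\tau L}v\quad\text{on }I_1 .
\end{equation}
The restriction $w$ of $v_F$ to $I_1$ is an arbitrary element of $C_c^\infty(I_1)$, and $v_F\circ g_k=\omega_kw$. Differentiating \eqref{rel} at $\tau=0$ gives
\[
i\big((g_k')^{-1}\partial_x\big)^2(\omega_kw)-(a\circ g_k)\,\omega_kw=\omega_k(iw''-aw).
\]
The coefficient of $w''$ shows that $g_k'$ is a constant $\epsilon_k\in\{\pm1\}$. The coefficient of $w'$ then shows that $\omega_k$ is constant. Note that $\epsilon_1=\omega_1=1$.

\emph{Step 3: the Green function.} Fix $x_1\in I_1$ and put $x_k=g_k(x_1)$. Let $\kappa$ be large and lie on one of the rays $\arg\kappa=-\pi/6$ and $\arg\kappa=-\pi/3$. Then $\re\kappa\ge|\kappa|/2$ and $\re(i\kappa^2)>0$. Since $e^{\tau L}$ is a contraction on $L^2$, we may multiply \eqref{rel} by $e^{-i\kappa^2\tau}$ and integrate over $\tau>0$. Here
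\[
i\kappa^2-L=i(-\partial_x^2+\kappa^2-ia),
\]
and the inverse of this operator is bounded from $H^{-1}$ to $H^1$. Take $v=v_F$ and let $w$ tend to $\delta_{x_1}$ in $H^{-1}$. We find that the solution $\Phi$ of
\[
-\Phi''+(\kappa^2-ia)\Phi=\sum_{k\in\Gamma}\omega_k\delta_{x_k}\quad\text{on }\T
\]
satisfies
\begin{equation}\label{Cauchy}
\Phi(x_k+\epsilon_kr)=\omega_k\Phi(x_1+r)\qquad\text{for small }|r| .
\end{equation}

Lift $\Phi$ to $\R$. Then $\Phi=\Phi^0+\frac1{2\kappa}e^{-\kappa|\cdot|}*(ia\Phi)$, where
\[
\Phi^0(x)=\frac1{2\kappa}\sum_{k\in\Gamma}\sum_{j\in\mathbb Z}\omega_ke^{-\kappa|x-x_k-2\pi j|}.
\]
Let $\Delta(x)$ be the distance from $x$ to $\{x_1,\dots,x_n\}$ on $\T$, and use the norm $\|\Phi\|_*=\sup e^{\Delta\re\kappa}|\Phi|$. We have $\|\Phi^0\|_*\le C/|\kappa|$. Also
\[
|x-y|+\Delta(y)-\Delta(x)\ge\max(0,|x-y|-\pi),
\]
so the convolution term has norm at most $C|\kappa|^{-1}\|\Phi\|_*$. It follows that $\|\Phi-\Phi^0\|_*\le C|\kappa|^{-2}$. Hence, for each $x$, as $|\kappa|\to\infty$ on the two rays,
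\begin{equation}\label{asym}
2\kappa\,e^{\kappa\Delta(x)}\Phi(x)\longrightarrow\sum_{k:\ \dist(x,x_k)=\Delta(x)}\omega_k .
\end{equation}

\emph{Step 4: the gaps agree.} Fix a sign $\pm$. Moving from $x_k$ in the direction $\pm\epsilon_k$, let $x_{k'}$ be the next point of $\{x_1,\dots,x_n\}$, and let $d_k^\pm$ be the distance travelled. On $[0,d_k^\pm]$ put
\[
a_k(r)=a(x_k\pm\epsilon_kr),\qquad \Phi_k(r)=\bar\omega_k\Phi(x_k\pm\epsilon_kr).
\]
We claim that
\begin{equation}\label{gaps}
d_k^\pm=d_l^\pm\quad\text{and}\quad a_k=a_l\ \text{ on }[0,d_k^\pm/2]\qquad(k,l\in\Gamma).
\end{equation}
Assume $d:=d_k^\pm\le d_l^\pm$. The function $\Phi_k$ solves $w''=(\kappa^2-ia_k)w$. Let $\mathsf C_k$ and $\mathsf S_k$ be the solutions with Cauchy data $(1,0)$ and $(0,1)$ at $r=0$. They are entire functions of $\kappa^2$, and the usual Volterra iteration gives
\[
|\mathsf C_k|+|\kappa|\,|\mathsf S_k|\le Ce^{r|\re\kappa|}\qquad(|\kappa|\ge1).
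\]
By \eqref{Cauchy}, $\Phi_k$ and $\Phi_l$ have the same Cauchy data at $0+$. Therefore
\[
\Phi(x_1)\,(\mathsf C_k\mathsf S_l-\mathsf C_l\mathsf S_k)=\Phi_k\mathsf S_l-\Phi_l\mathsf S_k .
\]
Fix $r\in(0,d/2]$. By \eqref{asym}, on the two rays the right-hand side is $O(|\kappa|^{-2})$ and $2\kappa\Phi(x_1)\to1$. So $\mathsf C_k\mathsf S_l-\mathsf C_l\mathsf S_k$ is an entire function of $\kappa^2$, of order at most $1/2$, which tends to $0$ along two distinct rays. These rays bound two sectors of opening less than $2\pi$. By the Phragm\'en--Lindel\"of and Liouville theorems, the function vanishes identically.

Now fix $\kappa$. Away from the finitely many zeros of $\mathsf S_k\mathsf S_l$ in $[0,d/2]$ we have $\mathsf C_k/\mathsf S_k=\mathsf C_l/\mathsf S_l$. Differentiation in $r$ gives $\mathsf S_k^2=\mathsf S_l^2$. Hence $\mathsf S_k''/\mathsf S_k=\mathsf S_l''/\mathsf S_l$, and so $a_k=a_l$ on $[0,d/2]$. In particular $\Phi_k(d/2)=\Phi_l(d/2)$. If $d<d_l^\pm$, then \eqref{asym} gives
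\[
2\kappa e^{\kappa d/2}\Phi_k(d/2)\to1+\bar\omega_k\omega_{k'},\qquad 2\kappa e^{\kappa d/2}\Phi_l(d/2)\to1 .
\]
This is impossible, since $|\bar\omega_k\omega_{k'}|=1$. So \eqref{gaps} holds.

\emph{Step 5: the symmetry.} Let $x_1$ move in $I_1$. The neighbour $k'$ does not change, because the arcs are disjoint. From $x_{k'}=x_k\pm\epsilon_kd_k^\pm$ we see that the derivative of $d_k^\pm$ in $x_1$ is $\pm(\epsilon_k\epsilon_{k'}-1)$. As \eqref{gaps} holds for every $x_1$, we obtain
\begin{equation}\label{orient}
\epsilon_k\epsilon_{k'}=\epsilon_l\epsilon_{l'}\qquad(k,l\in\Gamma),\quad\text{for each choice of the sign}.
\end{equation}

Fix $x_1$ again, and let $g$ be the isometry of $\T$ that extends $g_2$. It is not the identity, since $x_2\ne x_1$. Write $k\mapsto l$ if $g(x_k)=x_l$ and $g'=\epsilon_k\epsilon_l$. We have $1\mapsto2$. If $k\mapsto l$, then $g(x_k\pm\epsilon_kr)=x_l\pm\epsilon_lr$ for all $r$. By \eqref{gaps} and \eqref{orient} it follows that $k'\mapsto l'$ on both sides. Going round the circle, we see that every $k$ has an image. By \eqref{gaps}, $a\circ g=a$ on the two half-gaps adjacent to each $x_k$. These half-gaps cover $\T$, so $a\circ g=a$.

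Composition with $g$ therefore commutes with $e^{\tau L}$. By \eqref{rel}, the function $e^{\tau L}(h_j\circ g-\omega_2h_j)$ vanishes on $I_1$ for all $\tau\ge0$. Lemma~\ref{lem:UC} gives $h_j\circ g=\omega_2h_j$. Thus $(g,\omega_2)$ is a symmetry, which is a contradiction.
\end{proof}

\subsection{Density of the range}

\begin{proof}[\bf Proof of Proposition~\ref{prop:dense}]
Fix $s\in\cI$, take $n_*$ from Lemma~\ref{lem:sep}, and let $y\in Y$. Then $y$ is smooth. By Proposition~\ref{prop:rigid}, almost every $\zeta$ is rough and makes the $N$ numbers $z_k[u(n_*)](s)$ pairwise distinct. Fix such a $\zeta$, and suppose that $\varphi(n_*)\in H^{-1}$ annihilates the range of $D_\zeta S_{n_*}(y;\zeta)$. The corresponding adjoint solution $\varphi$ is invisible, so \eqref{Vdm} holds.

By continuity, the functions $z_k[u(t)]$ take distinct values on a fixed neighbourhood of $s$, for all $t$ close to $n_*$. There the matrix $(z_k[u(t)]^j)_{0\le j<N,\,1\le k\le N}$ has an inverse that is smooth in the space variable. Hence every $\varphi_k(t)$ vanishes on this neighbourhood. So $\varphi$ vanishes on a nonempty open subset of $(0,n_*)\times\T$, and Lemma~\ref{lem:UC} gives $\varphi\equiv0$.
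\end{proof}

\section{Exponential mixing for the random equation}\label{sec:proof}

\begin{proof}[\bf Proof of the Main Theorem]
We take $X=H^1$, $S=S_1$, and the set $Y$ of \eqref{Y}. Hypothesis $(\mathbf{H5})$ is part of $(\mathbf{S2})$. Hypothesis $(\mathbf{H3})$ follows from Proposition~\ref{prop:quoted}(a). Hypothesis $(\mathbf{H2})$ holds for every $n_*$ by Proposition~\ref{prop:compact}.

We check $(\mathbf{H1})$. Let $w_i\in S_{n_i}(B;K^{n_i})$, with $B$ bounded and $n_i\to\infty$. By Proposition~\ref{prop:quoted}(b), $\dist_{H^1}(w_i,Y_k)\to0$ for every $k$. The sets $Y_k$ are compact in $H^1$, so a subsequence of $(w_i)$ converges to a point of $Y$. This proves the uniform attraction. For the second part, let $B_0$ be the closed $1$-neighbourhood of $Y_2$ in $H^1$, and let $G=C(1+E)$.

If there is no symmetry, Proposition~\ref{prop:dense} gives $(\mathbf{H4})$. Theorem~\ref{thm:crit} then yields (i).

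Now let $(g,\omega)$ be a symmetry. If $u$ solves \eqref{NLS}, so does $\bar\omega\,u\circ g$, with the same force. By uniqueness of solutions, the closed subspace $\Sigma=\{u:u\circ g=\omega u\}$ is invariant. It is proper because $g$ is not the identity. By $(\mathbf{H1})$, the set $\bigcup_nS_n(0;K^n)\subset\Sigma$ is relatively compact. The Krylov--Bogolyubov argument therefore gives an invariant measure on $\Sigma$. Its image under a nonzero functional that vanishes on $\Sigma$ is a Dirac mass. This proves (ii).
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor}]
In each case we exclude symmetries. In (a), the constant Fourier coefficient forces $\omega=1$. Then $e^{ig(x)}=e^{ix}$, so $g$ is the identity.

In (b) and (c), a reflection symmetry would make $e^{2ikx}$ a constant multiple of a real function on an interval, which is false. A nonempty set contained in an arc of length less than $\pi$ is not invariant under any nontrivial rotation. Applied to $\supp\chi$ and to $\supp a$, this settles (b) and the last assertion of (c). The remaining rotations in (c), and all isometries in (d), are excluded by assumption.
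\end{proof}

\appendix

\section{Haar series}

For $j\ge0$ and $0\le l<2^j$, let $\mathsf w_{jl}$ equal $1$ on the left half of $[l2^{-j},(l+1)2^{-j})$, $-1$ on the right half, and $0$ elsewhere.

\begin{lemma}\label{lem:Haar}
Let $c_j\ne0$ and $\sum|c_j|<\infty$. Let the components of the vectors $\gamma_*,\gamma_{jl}\in\R^m$ be i.i.d.\ and bounded, with a lower semicontinuous density whose support contains $0$. Then the law of
\[
\xi=\gamma_*+\sum_{j\ge0}c_j\sum_l\gamma_{jl}\mathsf w_{jl}
\]
satisfies the requirements of $(\mathbf{S2})$.
\end{lemma}

\begin{proof}
The product structure is clear, so we only prove roughness. Put $\Sigma_j=\sum_{i\ge j}|c_i|$. The series converges uniformly, so $\xi$ has one-sided limits. Its jump at the midpoint $t_{jl}$ of $\supp\mathsf w_{jl}$ has the form
\[
J_{jl}=-2c_j\gamma_{jl}+(\text{terms from levels higher than }j),\qquad |J_{jl}|\le C\Sigma_j .
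\]
We have $|c_j|\ge j^{-2}\Sigma_j$ for infinitely many $j$. Otherwise $\Sigma_{j+1}\ge(1-j^{-2})\Sigma_j$ for all large $j$, which contradicts $\Sigma_j\to0$. From now on $j$ runs over this infinite set.

Fix a compact interval $I$ with distinct rational endpoints. For large $j$ choose $m$ consecutive points $t_{jl}$ inside $I$. Let $D_j$ be the $m\times m$ matrix with rows $-J_{jl}/(2c_j)$, so that $\|D_j\|\le Cj^2$. Suppose that $\alpha\cdot\xi\in H^1(I)$ for some nowhere vanishing $\alpha\in H^1(I;\R^m)$. Then $\alpha(t_{jl})\cdot J_{jl}=0$. Since $\alpha$ is $\frac12$-H\"older, the least singular value of $D_j$ is $O(j^22^{-j/2})$. Hence $\det D_j\to0$.

On the other hand, condition on the levels higher than $j$. The rows of $D_j$ are then fixed translates of the independent vectors $\gamma_{jl}$. These have bounded support and a common density. So each of them lies in a given slab of width $2\varepsilon$ with probability at most $\varpi(\varepsilon)$, where $\varpi(\varepsilon)\to0$ as $\varepsilon\to0$. The number $|\det D_j|$ is the product of the distances from each row to the span of the preceding rows. Thus $\mathbb P(|\det D_j|<\varepsilon^m)\le m\varpi(\varepsilon)$ for all $j$. By Fatou's lemma, $\mathbb P(\det D_j\to0)=0$.

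So almost surely every such $I$ has the property in Definition~\ref{def:rough}, with $k=0$.
\end{proof}

\begin{remark}\label{rem:Haar}
The series displayed in \cite[$(\mathbf{S2})$]{CXZ} starts at $j=1$, although the Haar system is used there as a basis. Our theorem also holds under this literal reading, that is, with $c_0=0$. Take for $\cE$ the closed span of the remaining Haar functions. Completeness of the basis was used in two places.

First, the proof of Proposition~\ref{prop:dense} deduces invisibility from \eqref{dual}. This remains valid, because a continuous function orthogonal to $\cE$ is zero.

Second, Lemma~\ref{lem:sep} needs each state reached at an integer time $n$ to be a limit of states reached by controls in $\cE^n$. To see this, add to each unit block of the control the vector multiple of
\[
\varepsilon^{-1}\big(\mathbf 1_{[1/2-\varepsilon,1/2]}-\mathbf 1_{[1/2,1/2+\varepsilon]}\big)
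\]
that cancels its $\mathsf w_{00}$-component. The primitive of this correction is bounded and is supported in a set of measure $O(\varepsilon)$. Adding the primitive, multiplied by the $\hat h_j$, to the original solution gives a solution of the new equation up to an error $O(\varepsilon)$ in $L^1(0,n;H^1)$. So the final state changes by $O(\varepsilon)$.
\end{remark}

\section{Unique continuation}

Results of the following kind are classical; see \cite{Isa}. We include a proof at the regularity that we need.

\begin{lemma}\label{lem:UC}
Let $V,W\in C([0,T];H^1)$, and let $\varphi\in C([0,T];H^{-1})$ solve
\[
\varphi_t=i\varphi_{xx}+V\varphi+W\bar\varphi .
\]
If $\varphi$ vanishes on a nonempty open subset of $(0,T)\times\T$, then $\varphi\equiv0$.
\end{lemma}

\begin{proof}
Suppose that $\varphi$ vanishes on an arc for $|t-t_0|<2\tau$. Cut the circle inside this arc. For these times, $\varphi$ becomes a solution on the line supported in $2\le x\le9$.

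Let $P=i\partial_t+\partial_x^2$, $\beta=41/\tau^2$ and $\phi=x^2/2-\beta(t-t_0)^2$. The symmetric and antisymmetric parts of $e^{s\phi}Pe^{-s\phi}$ are
\[
i\partial_t+\partial_x^2+s^2x^2\qquad\text{and}\qquad-s(2x\partial_x+1)-is\phi_t .
\]
Their commutator is $-4s\partial_x^2+4s^3x^2-2s\beta$. Hence, for $s\ge\sqrt\beta$ and $v\in C_c^\infty(\{x>1\})$,
\begin{equation}\label{Carl}
4s\|\partial_x(e^{s\phi}v)\|_{L^2}^2+2s^3\|e^{s\phi}v\|_{L^2}^2\le\|e^{s\phi}Pv\|_{L^2}^2 .
\end{equation}
By mollification, \eqref{Carl} extends to all $v\in L^2$ with compact support in $\{x>1\}$ and $Pv\in L^2$. In particular such $v$ satisfy $v_x\in L^2$.

Let $\chi\in C_c^\infty((t_0-2\tau,t_0+2\tau))$ and $w=\chi(t)\varphi$. Then
\[
Pw=i(\chi'\varphi+Vw+W\bar w),
\]
so $w$ and $Pw$ belong to $L^2_tH^{-1}_x$. Convolution in $x$ with $\mathbf 1_{[0,10]}$ maps $H^{-1}$ to $L^2$ and commutes with $P$. Applying the previous observation to $v=\mathbf 1_{[0,10]}*w$, we get $w-w(\cdot,\cdot-10)\in L^2$. The two terms have disjoint supports, so $w\in L^2$. As $\chi$ was arbitrary, $\varphi$ is locally square integrable, and therefore $Pw\in L^2$.

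Now take $\chi=1$ for $|t-t_0|\le\tau$ and apply \eqref{Carl} to $w$. For large $s$ the potential terms are absorbed, and
\[
\|e^{s\phi}w\|_{L^2}\le\|e^{s\phi}\chi'\varphi\|_{L^2}.
\]
The right-hand side stays bounded as $s\to\infty$, because $\phi<0$ on the support of $\chi'\varphi$. For $t$ near $t_0$ we have $\phi\ge1$ on the support of $w$. Thus $\varphi(t)=0$ for $t$ near $t_0$, and uniqueness for the Cauchy problem gives $\varphi\equiv0$.
\end{proof}

\end{document}
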